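# Fractional-order operators with rough symbols on domains: $C^\infty$ boundary regularity and strict convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a strongly elliptic operator of order $2a$ on $\mathbb R^n$ with an even, homogeneous symbol, and let $d$ be the distance to the boundary of a smooth bounded domain $\Omega$. When the symbol is $C^\infty$ for $\xi\ne0$, the $\mu$-transmission theory of Hörmander and Grubb shows that the Dirichlet problem with smooth data has its solutions in $d^aC^\infty(\overline\Omega)$. Generators of general symmetric stable processes lie outside this theory: their symbols are only Hölder continuous, and they need not be pseudolocal. We prove that on a convex domain with positively curved boundary, the full $C^\infty$ result holds for every *continuous* symbol. We also obtain Fredholm solvability in a scale of Hilbert spaces, for variable coefficients, and solve the nonhomogeneous boundary problems. The geometric condition is exact: a smooth domain has the $C^\infty$ property for all symmetric stable operators if and only if it is convex with positively curved boundary.

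## Introduction

The Dirichlet problem
$$r^+Pu=f\ \text{ in }\Omega,\qquad \operatorname{supp}u\subset\overline\Omega, \tag{1}$$
for elliptic operators of noninteger order was solved by Vishik and Eskin in Sobolev spaces with exponents in a short interval, see [E81]. Grubb [G15], building on Hörmander's $\mu$-transmission condition, determined the solutions for smoother data. For $(-\Delta)^a$, and for the other strongly elliptic classical pseudodifferential operators of order $2a$ with even symbol, her theory gives on every smooth bounded domain
$$f\in C^\infty(\overline\Omega)\iff u\in \mathcal E_a(\overline\Omega):=e^+d^aC^\infty(\overline\Omega). \tag{2}$$
Here $r^+$ is restriction to $\Omega$, $e^+$ is extension by zero, and $d$ is smooth on $\overline\Omega$, positive in $\Omega$, and equal to the distance to $\partial\Omega$ near $\partial\Omega$.

The class that is natural in probability theory is much larger. Up to sign, the generators of the nondegenerate symmetric $2a$-stable processes, $0<a<1$, are the *stable operators*
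$$L=\int_{S}D_\theta\,d\sigma(\theta),\qquad D_\theta u(x)=\int_0^\infty\frac{2u(x)-u(x+t\theta)-u(x-t\theta)}{t^{1+2a}}\,dt. \tag{3}$$
Here $\sigma$ is any finite positive measure on the unit sphere $S$ that is not carried by a hyperplane. The symbol $c_a\int|\xi\cdot\theta|^{2a}d\sigma(\theta)$ is in general only Hölder continuous. A basic example is $\sum_j(-\partial_j^2)^a$, which spreads a point singularity along the coordinate lines. Since solutions of (1) are singular at the boundary, even their interior smoothness is then in question.

For this class only a bounded amount of regularity has been known. Ros-Oton and Serra [RS16] proved that $u/d^a\in C^{a-\varepsilon}(\overline\Omega)$ on $C^{1,1}$ domains. Ros-Oton and Valdinoci [RV16] proved interior $C^{1+3a-\varepsilon}$ regularity on convex domains, and found a smooth nonconvex domain where interior $C^{3a+\varepsilon}$ regularity fails. Grube and Ros-Oton [GR26] recently obtained $C^a$ regularity up to the boundary for all symmetric elliptic Lévy operators of order $2a$. The higher-order results of Abatangelo and Ros-Oton [AR20] require a smoothness of the kernel that grows with the order. Those of Abels and Grubb [AG23] relax the smoothness in $x$ but retain it in $\xi$.

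We show that smoothness of the symbol can be replaced entirely by curvature of the boundary. A smooth bounded domain will be called **strictly convex** if it is convex and all principal curvatures of its boundary are positive. Throughout, $n\ge2$ and $a>-1$. The Sobolev spaces $\dot H^s$ and $\overline H^s$ are recalled in Section 1.

**Theorem 1.** *Let $\Omega$ be strictly convex. Let $p$ be continuous on $\mathbb R^n\setminus\{0\}$, even and homogeneous of degree $2a$, with $\operatorname{Re}p>0$, and let $P=p(D)$. For every $f\in C^\infty(\overline\Omega)$, the unique solution $u\in\dot H^a(\overline\Omega)$ of (1) belongs to $\mathcal E_a(\overline\Omega)$. The mapping*
$$r^+P\colon\mathcal E_a(\overline\Omega)\to C^\infty(\overline\Omega)$$
*is a bijection.*

Variable coefficients can be included. Let $\mathcal A^{2a}$ consist of the functions $p(x,y,\xi)$ that are even and homogeneous of degree $2a$ in $\xi$, and whose derivatives in $(x,y)$ of all orders are continuous on $\mathbb R^{2n}\times S$. No $\xi$-derivative is assumed to exist. For $u\in C_0^\infty$ put
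$$Pu(x)=(2\pi)^{-n}\int\Big(\int e^{i(x-y)\cdot\xi}p(x,y,\xi)u(y)\,dy\Big)d\xi. \tag{4}$$
We call $P$ strongly elliptic if $\operatorname{Re}p(x,x,\xi)>0$ on $\overline\Omega\times S$. In Section 2 we define Hilbert spaces $X^k$ and $Y^k$, $k\ge0$, with $X^0=\dot H^a(\overline\Omega)$ and $Y^0=\overline H^{-a}(\Omega)$.

**Theorem 2.** *Let $\Omega$ be strictly convex and let $P$ be strongly elliptic with amplitude in $\mathcal A^{2a}$. Then $r^+P\colon X^k\to Y^k$ is Fredholm of index $0$ for every $k\ge0$, and so is $r^+P\colon\mathcal E_a(\overline\Omega)\to C^\infty(\overline\Omega)$. Every solution $u\in\dot H^a(\overline\Omega)$ of (1) satisfies (2). For $t\ge-a$ it also satisfies*
$$f\in\overline H^t(\Omega)\implies u\in X^{t+a}\subset H^{t+2a}_{\rm loc}(\Omega). \tag{5}$$
*If moreover $t>2m+t_0$, where $m\in\mathbb N_0$ and $t_0$ depends only on $n$ and $a$, then $u\in e^+d^aC^m(\overline\Omega)$.*

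The nonhomogeneous problems of [G15] are solvable in the same generality. The simplest case is the following.

**Theorem 3.** *Let $\Omega$ and $P$ be as in Theorem 1, with $a>0$. For $f\in C^\infty(\overline\Omega)$ and $\varphi\in C^\infty(\partial\Omega)$ there is a unique $u\in e^+d^{a-1}C^\infty(\overline\Omega)$ with*
$$r^+Pu=f,\qquad (d^{1-a}u)|_{\partial\Omega}=\varphi.$$

For stable operators, the domains on which (2) holds are determined completely.

**Theorem 4.** *Let $0<a<1$ and let $\Omega$ be smooth, bounded and connected. The following are equivalent.*

1. *$\Omega$ is strictly convex.*
2. *For every stable operator $L$ and every $f\in C^\infty(\overline\Omega)$, the solution $u\in\dot H^a(\overline\Omega)$ of $r^+Lu=f$ lies in $\mathcal E_a(\overline\Omega)$.*
3. *This holds for $f=1$ and the operators $L=(-\Delta)^a+D_\theta$, $\theta\in S$.*

The proofs do not use factorization of the symbol. We write $p(D)$ as $U^*pU$, up to a fixed weight. Here $U$ lists the moments of a function against Gegenbauer polynomials of one linear variable, and $p$ acts by multiplication on $S$. The main estimate says that on a strictly convex domain $U$ changes polynomial degrees by at most a fixed factor, modulo rapidly decreasing errors. Hence the norm of $r^+p(D)\colon X^k\to Y^k$ is bounded by a constant times $\sup_S|p|$, for every $k$. A compactness property that holds for smooth symbols then passes to their uniform limits.

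The part concerning the ball is classical in substance. Ridge polynomials on the ball are studied in Logan and Shepp [LS75] and Petrushev [P98]. The action of $(-\Delta)^a$ on weighted orthogonal polynomials was found by Dyda, Kuznetsov and Kwaśnicki [DKK17]. That anisotropic operators preserve polynomials on ellipsoids is familiar from Eshelby's inclusion problem, cf. [AB75]; for stable operators and constant data see [R16]. Scales of spaces built from orthogonal polynomials were used by Monard [M20] for the X-ray transform on disks. The new step is the passage to all strictly convex domains, where no polynomial structure is preserved.

*Outline.* Section 1 fixes the spaces and operators and gives a lemma on block matrices. Section 2 establishes the factorization through $U$ and introduces $X^k$ and $Y^k$. Section 3 contains the estimates that use strict convexity. Homogeneous problems are solved in Section 4 and nonhomogeneous ones in Section 5. Section 6 treats stable operators.

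## 1. Function spaces and operators

### 1.1 Sobolev spaces

We write
$$\nu=a+n/2>0,\qquad B=\{|y|<1\},\qquad \rho(y)=1-|y|^2,$$
and $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$. For a smooth bounded $\Omega$, let
$$\dot H^s(\overline\Omega)=\{u\in H^s(\mathbb R^n)\mid \operatorname{supp}u\subset\overline\Omega\},\qquad \overline H^s(\Omega)=r^+H^s(\mathbb R^n).$$
The spaces $C_0^\infty(\Omega)$ and $C^\infty(\overline\Omega)$, respectively, are dense in these. The spaces
$$X=\dot H^a(\overline\Omega),\qquad Y=\overline H^{-a}(\Omega)$$
are antidual under $\langle f,u\rangle=\int f\bar u\,dx$. Since $2a>-n$ and the supports are bounded, we may norm $X$ by
$$\|u\|_X^2=(2\pi)^{-n}\int|\xi|^{2a}|\hat u|^2\,d\xi .$$
We give $Y$ the dual norm, so that $r^+(-\Delta)^a\colon X\to Y$ is unitary.

Fix an integer $m_0>|a|$. Multiplication by $\varphi$ has norm at most $C\|\varphi\|_{C^{m_0}(\overline\Omega)}$ on $X$ and on $Y$. The Fourier transform of $\rho_+^a$ is $c|\xi|^{-\nu}J_\nu(|\xi|)$, so $\mathcal E_a(\overline B)\subset\dot H^a(\overline B)$. By local coordinates, $\mathcal E_a(\overline\Omega)\subset X$.

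### 1.2 Operators

By a *symbol* we mean a measurable function with $p(t\xi)=|t|^{2a}p(\xi)$ for all real $t\neq0$ and $|p|_\infty:=\sup_S|p|<\infty$. Then $r^+p(D)\colon X\to Y$ has norm at most $|p|_\infty$.

Let $p\in\mathcal A^{2a}$. Multiply it by a cutoff function equal to $1$ near $\overline\Omega\times\overline\Omega$, and expand in a Fourier series in $(x,y)$. This gives
$$r^+P=\sum_{\alpha,\beta}e^{i\alpha\cdot x}\,r^+p_{\alpha\beta}(D)\,e^{i\beta\cdot x},\qquad |p_{\alpha\beta}|_\infty\le C_M(1+|\alpha|+|\beta|)^{-M}\ \text{ for all }M. \tag{1.1}$$
Here $\alpha,\beta$ run through a lattice and the $p_{\alpha\beta}$ are continuous symbols. Each $C_M$ is controlled by finitely many $(x,y)$-derivatives of $p$. Formula (1.1) defines $r^+Pu$ for all distributions $u$ supported in $\overline\Omega$, and shows that $r^+P\colon X\to Y$ is bounded.

**Lemma 1.1.** *If $P$ is strongly elliptic, then $r^+P\colon X\to Y$ is Fredholm of index $0$. If also $P=p(D)$, it is bijective.*

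*Proof.* The second assertion is the Lax–Milgram lemma.

For the first, average $p(x,y,O\xi)$ over rotations $O$ against a smooth approximate identity. This gives amplitudes $p_\varepsilon$, smooth for $\xi\ne0$, with $r^+P_\varepsilon\to r^+P$ in norm by (1.1). Up to an operator with smooth kernel, $P_\varepsilon$ is a classical pseudodifferential operator.

Suppose that $\operatorname{Re}p(x,x,\xi)\ge3c>0$ on $\overline\Omega\times S$. For small $\varepsilon$, Gårding's inequality gives
$$\operatorname{Re}\langle r^+P_\varepsilon u,u\rangle\ge2c\|u\|_X^2-C_\varepsilon\|u\|_{H^{a-1/2}}^2 .$$
Fix such an $\varepsilon$ with $\|r^+P-r^+P_\varepsilon\|\le c$. Then $r^+P$ is seen to be the sum of a coercive and a compact operator. $\square$

### 1.3 Graded spaces

A *graded space* is a Hilbert sum $\mathcal H=\bigoplus_{j\ge0}\mathcal H_j$. Let $\Lambda$ act on $\mathcal H_j$ as multiplication by $1+j$. For $k\geq0$ let $\mathcal H^k$ be the domain of $\Lambda^k$, with norm $\|\Lambda^ku\|$, and let $\mathcal H^\infty=\bigcap_k\mathcal H^k$. A bounded operator $T\colon\mathcal H\to\mathcal K$ between graded spaces has blocks $T_{ij}\colon\mathcal H_j\to\mathcal K_i$. We write $\|T\|_k$ for its norm from $\mathcal H^k$ to $\mathcal K^k$.

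**Definition 1.2.** $T$ is *admissible* if, for every $k\ge0$, $\|T\|_k<\infty$ and $\Lambda^kT\Lambda^{-k}-T$ is compact.

Bounded block diagonal operators are admissible. So are sums and products of admissible operators, and their limits with respect to all the norms $\|\cdot\|_k$.

**Lemma 1.3.** *Let $T\colon\mathcal H\to\mathcal K$ be bounded.*

$1^\circ$ *Suppose that the $\mathcal H_j$ are finite dimensional and that $\|T_{ij}\|\le C_M(1+|i-j|)^{-M}$ for all $M$. Then $T$ is admissible, and $\|T\|_k\le c_kC_M$ for $M\ge k+3$.*

$2^\circ$ *Suppose that for some $C_0$ and all $M$,*
$$\|T_{ij}\|\le C_M(1+i+j)^{-M}\quad\text{when }\ \tfrac{1+i}{1+j}\notin[C_0^{-1},C_0].$$
*Then $\|T\|_k$ and $\|T^*\|_k$ are finite for all $k\geq0$.*

$3^\circ$ *Suppose that $T$ is admissible and Fredholm of index $0$. Then $T\colon\mathcal H^k\to\mathcal K^k$ is Fredholm of index $0$ for $0\le k\le\infty$. Moreover, $u\in\mathcal H$ and $Tu\in\mathcal K^k$ imply $u\in\mathcal H^k$.*

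*Proof.* $1^\circ$ We have
$$\Big|\Big(\frac{1+i}{1+j}\Big)^k-1\Big|\le c_k\frac{(1+|i-j|)^{k+1}}{1+j}.$$
By Schur's test, $\Lambda^kT\Lambda^{-k}-T$ is a bounded operator times the compact operator $\Lambda^{-1}$.

$2^\circ$ Group the indices according to $2^r\le1+j<2^{r+1}$. The resulting blocks $T^{rs}$ have norm at most $\|T\|$. When $|r-s|$ exceeds a fixed number, their norm is $O(2^{-M\max(r,s)})$ for every $M$. Schur's test therefore applies to the matrix $2^{k(r-s)}\|T^{rs}\|$. The hypothesis is symmetric in $T$ and $T^*$.

$3^\circ$ For finite $k$, the operator on $\mathcal H^k$ is unitarily equivalent to a compact perturbation of $T$, so it has index $0$. Let $n_k$ be the dimension of its kernel, which is also the codimension of its range. Clearly $n_k\le n_0$. The natural map
$$\mathcal K^k/T\mathcal H^k\to\mathcal K/T\mathcal H$$
is onto, because $\mathcal K^k$ is dense in $\mathcal K$ and the target is finite dimensional. Hence $n_k\ge n_0$.

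So the kernels coincide and the natural map is injective. This proves the regularity statement for finite $k$, and hence for $k=\infty$. Finally $T\mathcal H^\infty=\mathcal K^\infty\cap T\mathcal H$, which has codimension $n_0$ in $\mathcal K^\infty$ by density. $\square$

## 2. Ridge polynomials and the spaces $X^k$, $Y^k$

### 2.1 A factorization

Let $C_j^\nu$ be the Gegenbauer polynomials. They are orthogonal on $[-1,1]$ for the weight $(1-t^2)^{\nu-1/2}$, and are bounded there by $C(1+j)^{2\nu}$. Put
$$E_j(r)=(j+\nu)^{1/2}r^{-\nu}J_{j+\nu}(r),$$
an entire function of parity $(-1)^j$. We use two classical formulas, see [W44], §§11.5 and 13.41:
$$e^{-irt}=2^\nu\Gamma(\nu)\sum_{j\ge0}(-i)^j(j+\nu)^{1/2}C_j^\nu(t)E_j(r), \tag{2.1}$$
$$\int_{\mathbb R}E_j(r)E_l(r)|r|^{2\nu-1}dr=\delta_{jl}. \tag{2.2}$$
For odd $j-l$, (2.2) holds by parity. For even $j-l$ it is the identity $\int_0^\infty J_{j+\nu}J_{l+\nu}\,dr/r=\delta_{jl}/(2j+2\nu)$.

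Let $\Omega$ be strictly convex. For $\omega\in S$, let $[\bar x(\omega)-w(\omega),\bar x(\omega)+w(\omega)]$ be the range of $x\cdot\omega$ on $\overline\Omega$, and put
$$\ell_\omega(x)=\frac{x\cdot\omega-\bar x(\omega)}{w(\omega)},\qquad (Uu)_j(\omega)=(j+\nu)^{1/2}\int u\,C_j^\nu(\ell_\omega)\,dx .$$
Thus $\ell_\omega$ maps $\overline\Omega$ onto $[-1,1]$. Let $Z$ be the graded space $\bigoplus_{j\ge0}L_2(S)$.

**Proposition 2.1.** *The operator $U\colon X\to Z$ is bounded. For every symbol $p$ and all $u,v\in X$,*
$$\langle r^+p(D)u,v\rangle=c_\nu\sum_{j\ge0}\int_Sp(\omega)w(\omega)^{-2\nu}(Uu)_j(\omega)\overline{(Uv)_j(\omega)}\,d\omega, \tag{2.3}$$
*where $c_\nu=(2\pi)^{-n}2^{2\nu-1}\Gamma(\nu)^2$.*

*Proof.* Let $u,v\in C_0^\infty(\Omega)$. The image of $u\,dx$ under $\ell_\omega$ has a density in $C_0^\infty(-1,1)$, so $(Uu)_j(\omega)$ decreases rapidly in $j$. By (2.1),
$$\hat u(r\omega)=2^\nu\Gamma(\nu)e^{-ir\bar x(\omega)}\sum_j(-i)^j(Uu)_j(\omega)E_j(w(\omega)r).$$
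Since $p$ is even,
$$\int p\,\hat u\,\overline{\hat v}\,d\xi=\frac12\int_Sp(\omega)\int_{\mathbb R}\hat u(r\omega)\overline{\hat v(r\omega)}\,|r|^{2\nu-1}dr\,d\omega .$$
Now (2.2) gives (2.3). The case $p=|\xi|^{2a}$ shows that $\|Uu\|_Z\le C\|u\|_X$. Both assertions extend to $X$ by density. $\square$

### 2.2 The ball

In this subsection $\Omega=B$, so $\ell_\omega(y)=y\cdot\omega$ and $w=1$. Let $\mathcal P_j$ denote the polynomials of degree at most $j$. Let $Y_j$ be the orthogonal complement of $\mathcal P_{j-1}$ in $\mathcal P_j$ with respect to $L_2(B,\rho^ady)$, and let $X_j=\rho_+^aY_j$.

**Proposition 2.2.** *The sums $X=\bigoplus X_j$ and $Y=\bigoplus Y_j$ are orthogonal, and $r^+p(D)$ is block diagonal for every symbol $p$. Each $q\in Y_j$ can be written*
$$q(y)=\int_Sg(\omega)C_j^\nu(y\cdot\omega)\,d\omega,\qquad \|g\|_{L_2(S)}\le C(1+j)^{1/2}\|q\|_Y. \tag{2.4}$$

*Proof.* Let $q\in\mathcal P_{j-1}$. Substituting $y=t\omega+\sqrt{1-t^2}\,z$ with $z\perp\omega$, we get
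$$\int_B\rho^aq\,C_j^\nu(y\cdot\omega)\,dy=\int_{-1}^1(1-t^2)^{\nu-1/2}C_j^\nu(t)\,\tilde q(t)\,dt,$$
where
$$\tilde q(t)=\int_{|z|<1}(1-|z|^2)^aq\big(t\omega+\sqrt{1-t^2}\,z\big)\,dz .$$
Terms that are odd in $z$ integrate to zero, so $\tilde q$ is a polynomial of degree less than $j$. Hence $C_j^\nu(y\cdot\omega)\in Y_j$.

It follows that $(Uu)_i=0$ when $u\in X_j$ and $i\neq j$. By (2.3), for $u\in X_j$,
$$r^+p(D)u=c_\nu(j+\nu)^{1/2}\int_Sp(\omega)(Uu)_j(\omega)C_j^\nu(y\cdot\omega)\,d\omega\in Y_j .$$
Take $p=|\xi|^{2a}$. The $X_j$ are then seen to be mutually orthogonal. The unitary operator $r^+(-\Delta)^a$ maps $X_j$ onto $Y_j$, since their dimensions agree, and this gives (2.4). An element of $X$ orthogonal to all $X_j$ annihilates all polynomials and is therefore zero. $\square$

Thus $X$ and $Y$ are graded, and the spaces $X^k$, $Y^k$ are defined. We recall the inequalities of Markov and Jackson in the forms
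$$\|q\|_{C^m(\overline B)}\le C_m(1+j)^{2m}\sup_B|q|\quad\text{for }q\in\mathcal P_j, \tag{2.5}$$
$$\inf_{q\in\mathcal P_j}\|\varphi-q\|_{C^{m_0}(\overline B)}\le C_M(1+j)^{-M}\|\varphi\|_{C^{M'}(\overline B)}, \tag{2.6}$$
where $M'$ depends on $M$.

**Lemma 2.3.** *There is a number $\kappa=\kappa(n,a)$ such that for $0\ne q\in\mathcal P_j$, the ratio of any two of the quantities $\sup_B|q|$, $\|q\|_Y$, $\|\rho_+^aq\|_X$ is at most $C(1+j)^\kappa$.*

*Proof.* Let $|q|_\rho$ be the norm in $L_2(B,\rho^ady)$. By (2.5),
$$\|q\|_Y+\|\rho^a_+q\|_X\le C\|q\|_{C^{m_0}}\le C(1+j)^{2m_0}\sup_B|q| .$$
Also by (2.5), $|q|\ge\frac12\sup_B|q|$ on a ball in $B$ of radius $c(1+j)^{-2}$. Hence $\sup_B|q|\le C(1+j)^{n+|a|}|q|_\rho$. Finally, $|q|_\rho^2\le\|q\|_Y\|\rho_+^aq\|_X$. These three inequalities give the assertion. $\square$

**Proposition 2.4.** $1^\circ$ *$X^\infty=\mathcal E_a(\overline B)$ and $Y^\infty=C^\infty(\overline B)$. Moreover, $X^k\subset \rho_+^aC^m(\overline B)$ when $k>2m+\kappa+1$.*

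$2^\circ$ *For $k\ge0$, $\overline H^{k-a}(B)\subset Y^k$ and $X^k\subset H^{k+a}_{\rm loc}(B)$.*

$3^\circ$ *Multiplication by $\varphi\in C^\infty(\overline B)$ is admissible on $X$ and on $Y$. Each of its norms $\|\cdot\|_k$ is bounded by a constant times a $C^{M'}$-norm of $\varphi$.*

*Proof.* $1^\circ$ Let $\varphi$ be smooth. By (2.6), the distance in $Y$ from $\varphi$ to $\mathcal P_j$ decreases rapidly, and so does the distance in $X$ from $\rho_+^a\varphi$ to $\rho^a_+\mathcal P_j$. Hence $\varphi\in Y^\infty$ and $\rho_+^a\varphi\in X^\infty$.

Conversely, let $\sum\rho_+^aq_j\in X^k$ or $\sum q_j\in Y^k$, with $q_j\in Y_j$. By Lemma 2.3 and (2.5),
$$\|q_j\|_{C^m}\le C(1+j)^{2m+\kappa-k}.$$
This is summable when $k>2m+\kappa+1$.

$2^\circ$ The operator
$$\mathcal L=-\rho^{-a}\sum_{i,l}\partial_i\,\rho^a(\delta_{il}-y_iy_l)\,\partial_l=-\Delta+(y\cdot\nabla)^2+2\nu\,y\cdot\nabla$$
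is symmetric on $C^\infty(\overline B)\subset L_2(B,\rho^ady)$ and preserves each $\mathcal P_j$. It therefore acts on $Y_j$ as multiplication by $j(j+2\nu)$. For smooth $f$ and $m\in\mathbb N_0$ we obtain
$$\|f\|_{Y^{2m}}\le C\|(1+\mathcal L)^mf\|_Y\le C\|f\|_{\overline H^{2m-a}} .$$
The operator $\rho^a\mathcal L\rho^{-a}$ is elliptic in $B$ and acts on $X_j$ by the same eigenvalue. The interior elliptic estimate then gives $\|\chi u\|_{H^{2m+a}}\le C\|u\|_{X^{2m}}$ for $\chi\in C_0^\infty(B)$. The general case follows by interpolation.

$3^\circ$ Multiplication by a polynomial of degree less than $|i-j|$ has vanishing $(i,j)$-block. By (2.6), the $(i,j)$-block of $\varphi$ therefore has norm at most $C_M(1+|i-j|)^{-M}\|\varphi\|_{C^{M'}}$. Apply Lemma 1.3 $1^\circ$. $\square$

### 2.3 The spaces on $\Omega$

Let $\Omega$ be strictly convex. We may assume that $0\in\Omega$ and $\partial\Omega=\{R_0(\omega)\omega\mid\omega\in S\}$. Choose $0<\delta<\min R_0$ and a smooth nondecreasing function $\psi$ that vanishes near $0$ and has $\psi(1)=1$. Then
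$$\Phi(r\omega)=r\big(\delta+(R_0(\omega)-\delta)\psi(r)\big)\omega$$
is a diffeomorphism of $\mathbb R^n$ taking $\overline B$ onto $\overline\Omega$.

**Definition 2.5.** We identify the spaces $X$ and $Y$ over $\Omega$ with those over $B$ by
$$u\mapsto\tilde u=|\det\Phi'|\,u\circ\Phi,\qquad f\mapsto\tilde f=f\circ\Phi. \tag{2.7}$$
The norms, the gradings and the spaces $X^k$, $Y^k$ over $\Omega$ are transported from $B$ in this way.

The identification preserves the pairing, and the new norms on $X$ and $Y$ are equivalent to the old ones. Proposition 2.4 carries over to $\Omega$, with $d^a$ in place of $\rho^a$. The Riesz isometry $A_0\colon X\to Y$ for the new norms is block diagonal.

## 3. The estimates on strictly convex domains

We begin with a statement in one variable, proved by almost analytic extension. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Lemma 3.1.** *Let $f$ and $b$ vary in a bounded subset of $C^\infty(\mathbb T)$, with $-1\le f\le1$. There are constants $C_0\ge1$ and $C_M$, where $C_0$ does not depend on $M$, such that*
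$$\Big|\int_{\mathbb T}b(\phi)\,q(f(\phi))\,e^{-il\phi}d\phi\Big|\le C_M|l|^{-M}\sup_{[-1,1]}|q|$$
*for all $M$, all polynomials $q$ of degree at most $N$, and all integers $l$ with $|l|\ge C_0(1+N)$.*

*Proof.* Let $\sup_{[-1,1]}|q|=1$ and $M\ge2$, and let $K\ge1$ be a bound for $|f''|$. Put
$$F(\phi,\eta)=\sum_{m\le M}f^{(m)}(\phi)\frac{(i\eta)^m}{m!},$$
and define $\tilde b(\phi,\eta)$ from $b$ in the same way. The operator $\partial_\eta-i\partial_\phi$ applied to $F$ or to $\tilde b$ gives $O(|\eta|^M)$. There is an $\eta_M>0$ such that
$$|F-f-i\eta f'|\le K\eta^2\quad\text{for }|\eta|\le\eta_M .$$

The functions $1\pm f$ are nonnegative, so $(f')^2\le2K(1\pm f)$. Hence
$$|1\pm F|\le\big((1\pm f)^2+2K\eta^2(1\pm f)\big)^{1/2}+K\eta^2\le1\pm f+2K\eta^2 .$$
Adding the two inequalities gives
$$|1+F|+|1-F|\le2+4K\eta^2\le2\cosh(2\sqrt K\eta).$$
Bernstein's inequality for the ellipses with foci $\pm1$, together with Markov's inequality, now yields
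$$|q(F)|\le e^{2\sqrt KN|\eta|},\qquad |q'(F)|\le N^2e^{2\sqrt KN|\eta|} .$$

Take $C_0=4\sqrt K$, and consider
$$J(\eta)=\int_{\mathbb T}\tilde b\,q(F)\,e^{-il(\phi+i\eta)}d\phi,\qquad l\eta\le0,\quad|\eta|\le\eta_M .$$
Then $|J(\eta)|\le Ce^{-|l\eta|/2}$. By periodicity, $J'(\eta)$ is obtained by applying $\partial_\eta-i\partial_\phi$ to the integrand, so
$$|J'(\eta)|\le Cl^2|\eta|^Me^{-|l\eta|/2}.$$
Integration from the endpoint $|\eta|=\eta_M$ gives $|J(0)|\le C|l|^{1-M}$. Since $M$ is arbitrary, this proves the lemma. $\square$

The curvature of the boundary enters in the next lemma. A *defining function* for $\Omega$ is a function $\rho_\Omega\in C^\infty(\mathbb R^n)$ that is positive in $\Omega$, negative outside $\overline\Omega$, and has nonzero gradient on $\partial\Omega$.

**Lemma 3.2.** *Let $\Omega$ be strictly convex with defining function $\rho_\Omega$. Let $f$ and $b$ vary in a bounded subset of $C^\infty(\overline\Omega)$, with $-1\le f\le1$. There are constants $C_0$ and $C_M$ such that*
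$$\Big|\int_\Omega C_j^\nu(\ell_\omega)\,q(f)\,b\,\rho_\Omega^a\,dx\Big|\le C_M(1+j)^{-M}\sup_{[-1,1]}|q| \tag{3.1}$$
*for all $M$, all $\omega\in S$, and all polynomials $q$ with $1+j\ge C_0(1+\deg q)$.*

*Proof.* Let $x_\pm\in\partial\Omega$ be the points where $\ell_\omega=\pm1$. They depend smoothly on $\omega$, since the Gauss map is a diffeomorphism. Put
$$x(t)=\tfrac{1+t}2x_++\tfrac{1-t}2x_-,$$
so that $\ell_\omega(x(t))=t$.

This chord lies in $\Omega$ for $|t|<1$ and is transversal to $\partial\Omega$ at its ends. Also, $\nabla\rho_\Omega(x_\pm)$ is parallel to $\omega$. Therefore, for $z\in\omega^\perp$,
$$\rho_\Omega(x(t))=(1-t^2)\alpha(t),\qquad \nabla\rho_\Omega(x(t))\cdot z=(1-t^2)\beta(t)\cdot z,$$
where $\alpha$ and $\beta$ are smooth and $\alpha>0$ on $[-1,1]$. Taylor's formula gives, for all $\phi\in\mathbb T$,
$$\rho_\Omega\big(x(\cos\phi)+z\sin\phi\big)=h(\phi,z)\sin^2\phi,$$
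with the smooth function
$$h(\phi,z)=\alpha(\cos\phi)+\sin\phi\;\beta(\cos\phi)\cdot z+\int_0^1(1-s)\,\rho_\Omega''\big(x(\cos\phi)+sz\sin\phi\big)(z,z)\,ds .$$
Note that $h(-\phi,-z)=h(\phi,z)$.

Let $\zeta\in\omega^\perp$ be a unit vector. The function $s\mapsto h(\phi,s\zeta)$ is positive at $s=0$. We claim that it has exactly one positive zero $R(\phi,\zeta)$, and that this zero is simple. If $\sin\phi\ne0$, this holds because a ray from an interior point of a convex domain meets the boundary once, transversally. If $\sin\phi=0$, the function is
$$\alpha(\pm1)+\tfrac12s^2\rho_\Omega''(x_\pm)(\zeta,\zeta),$$
and $\rho_\Omega''(x_\pm)(\zeta,\zeta)<0$ because the curvatures are positive. This proves the claim.

By the implicit function theorem, $R$ is smooth in $(\omega,\zeta,\phi)$. Moreover,
$$h(\phi,\tau R\zeta)=(1-\tau)h_1(\phi,\tau,\zeta),\qquad0\le\tau\le1,$$
where $h_1$ is smooth and positive. The parameters $(\omega,\zeta,\phi,\tau)$ range over a compact set, so all bounds below are uniform.

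Now change variables by $x=x(\cos\phi)+z\sin\phi$, $0<\phi<\pi$. Then $dx=w(\omega)\sin^n\phi\,d\phi\,dz$, and the integral in (3.1) equals
$$w(\omega)\int_0^\pi C_j^\nu(\cos\phi)\,G(\phi)\sin^{2\nu}\phi\,d\phi, \tag{3.2}$$
where
$$G(\phi)=\int_{h(\phi,z)>0}h(\phi,z)^a\,(b\,q(f))\big(x(\cos\phi)+z\sin\phi\big)\,dz .$$
This formula defines $G$ on all of $\mathbb T$, and the substitution $z\mapsto-z$ shows that $G$ is even. In polar coordinates,
$$G(\phi)=\int_{|\zeta|=1}\int_0^1(1-\tau)^a\tau^{n-2}\,h_1^aR^{n-1}\,(b\,q(f))\big(x(\cos\phi)+\tau R\zeta\sin\phi\big)\,d\tau\,d\zeta .$$

For fixed $(\tau,\zeta)$, the argument of $b\,q(f)$ is a smooth closed curve in $\overline\Omega$, parametrized by $\phi\in\mathbb T$. The weight $(1-\tau)^a\tau^{n-2}$ is integrable. Lemma 3.1 therefore shows that the Fourier coefficients of $G$ satisfy
$$|\hat G(l)|\le C_M|l|^{-M}\sup_{[-1,1]}|q|\quad\text{for }|l|\ge C_0(1+\deg q).$$

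Insert the cosine series of $G$ in (3.2). Since $\cos l\phi$ is a polynomial of degree $|l|$ in $\cos\phi$, the terms with $|l|<j$ contribute zero. The remaining terms contribute at most $C(1+j)^{2\nu}\sum_{|l|\ge j}|\hat G(l)|$. This gives (3.1), after doubling $C_0$. $\square$

**Theorem 3.3.** *Let $\Omega$ be strictly convex and $k\geq0$. For every symbol $p$,*
$$\|r^+p(D)u\|_{Y^k}\le C_k\,|p|_\infty\,\|u\|_{X^k}, \tag{3.3}$$
*where $C_k$ does not depend on $p$.*

*Proof.* We verify the hypothesis of Lemma 1.3 $2^\circ$ for $U\colon X\to Z$. Let $u\in X_j$, so that $\tilde u=\rho_+^aq$ with $q\in Y_j$ on $B$. By (2.4) and Lemma 2.3,
$$(Uu)_i(\omega)=(i+\nu)^{1/2}\int_SI_{ij}(\omega,\omega')g(\omega')\,d\omega',\qquad\|g\|_{L_2(S)}\le C(1+j)^{\kappa+1/2}\|u\|_X .$$
Here
$$\begin{aligned}
I_{ij}(\omega,\omega')&=\int_BC_j^\nu(y\cdot\omega')\,C_i^\nu\big(\ell_\omega(\Phi(y))\big)\,\rho^a\,dy\\
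&=\int_\Omega C_i^\nu(\ell_\omega(x))\,C_j^\nu\big(\Phi^{-1}(x)\cdot\omega'\big)\,|\det(\Phi^{-1})'|\,(\rho\circ\Phi^{-1})^a\,dx .
\end{aligned}$$

When $1+j\ge C_0(1+i)$, apply Lemma 3.2 on $B$ to the first expression, with $f=\ell_\omega\circ\Phi$. When $1+i\ge C_0(1+j)$, apply it on $\Omega$ to the second, with $f=\Phi^{-1}\cdot\omega'$. In both cases $I_{ij}=O((1+i+j)^{-M})$ for every $M$, uniformly in $\omega$ and $\omega'$. All other factors grow at most polynomially.

Since $U$ is bounded, Lemma 1.3 $2^\circ$ shows that $\|U\|_k$ and $\|U^*\|_k$ are finite. Formula (2.3) reads
$$r^+p(D)=c_\nu\,A_0\,U^*\,(p\,w^{-2\nu})\,U .$$
Multiplication by $p\,w^{-2\nu}$ is block diagonal on $Z$, with norm at most $C|p|_\infty$. This proves (3.3). $\square$

## 4. Solvability of homogeneous problems

Boundedness on each $X^k$ does not by itself give regularity of solutions. We need the compactness in Definition 1.2, and we prove it first for smooth symbols.

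**Proposition 4.1.** *Let $\Omega$ be strictly convex and let $p$ be a symbol that is $C^\infty$ on $S$. Then $r^+p(D)\colon X\to Y$ is admissible.*

*Proof.* On the ball, every operator with amplitude in $\mathcal A^{2a}$ is admissible. Indeed, in (1.1) the middle factors are block diagonal by Proposition 2.2, so that $\|r^+p_{\alpha\beta}(D)\|_k\le|p_{\alpha\beta}|_\infty$. The exponentials are admissible by Proposition 2.4 $3^\circ$, with norms growing polynomially in $\alpha$ and $\beta$. The series therefore converges in every norm $\|\cdot\|_k$.

An operator with kernel in $C^\infty(\overline B\times\overline B)$ is also admissible. It maps $X$ boundedly into each $Y^{k+1}$, and so is compact from $X^k$ to $Y^k$.

We reduce to these two cases by Kuranishi's substitution, cf. [H71]. Let $K=\mathcal F^{-1}p$, which is smooth away from $0$. Under (2.7), $r^+p(D)$ becomes the operator on $B$ with kernel $K(\Phi(x)-\Phi(y))$. Write
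$$\Phi(x)-\Phi(y)=E(x,y)(x-y),\qquad E(x,y)=\int_0^1\Phi'(y+s(x-y))\,ds .$$
Choose $\chi\in C_0^\infty(\mathbb R^{2n})$ equal to $1$ near the diagonal of $\overline B\times\overline B$, with $E$ invertible on its support.

The kernel $(1-\chi)K(\Phi(x)-\Phi(y))$ is smooth on $\overline B\times\overline B$. By a linear change of the frequency variable, $\chi K(\Phi(x)-\Phi(y))$ is the kernel of the operator (4) with amplitude
$$\chi(x,y)\,|\det E(x,y)|^{-1}\,p\big({}^tE(x,y)^{-1}\xi\big).$$
To justify this, first replace $p(\xi)$ by $p(\xi)e^{-\varepsilon|\xi|^2}$. For $u\in C_0^\infty$, the inner integral in (4) is then $O(|\xi|^{2a}(1+|\xi|)^{-M})$ uniformly in $\varepsilon$, so we may let $\varepsilon\to0$.

The amplitude just obtained is even and homogeneous of degree $2a$ in $\xi$. It is smooth in $(x,y)$ because $p$ is smooth on $S$. Hence it belongs to $\mathcal A^{2a}$. $\square$

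The change of variables in this proof differentiates $p$, and is unavailable for rough symbols. Theorem 3.3 allows us to pass to the limit nevertheless.

**Theorem 4.2.** *Let $\Omega$ be strictly convex and let $P$ have amplitude in $\mathcal A^{2a}$. Then $r^+P\colon X\to Y$ is admissible. In particular, $r^+P$ maps $\mathcal E_a(\overline\Omega)$ into $C^\infty(\overline\Omega)$.*

*Proof.* A continuous symbol $p$ is the uniform limit on $S$ of smooth symbols $p_\varepsilon$. By Theorem 3.3,
$$\|r^+p(D)-r^+p_\varepsilon(D)\|_k\le C_k|p-p_\varepsilon|_\infty\to0$$
for every $k$. So $r^+p(D)$ is admissible by Proposition 4.1.

For a general amplitude, each term in (1.1) is now known to be admissible. The series converges in every norm $\|\cdot\|_k$, by Theorem 3.3 and Proposition 2.4 $3^\circ$. The last assertion follows from Proposition 2.4 $1^\circ$. $\square$

*Proof of Theorems 1 and 2.* By Lemma 1.1 and Theorem 4.2, Lemma 1.3 $3^\circ$ applies to $r^+P$. Thus $r^+P\colon X^k\to Y^k$ is Fredholm of index $0$ for $0\le k\le\infty$. Moreover, a solution $u\in X$ with $f\in Y^k$ lies in $X^k$.

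By Proposition 2.4 $1^\circ$, the case $k=\infty$ gives (2) and the Fredholm property on $\mathcal E_a(\overline\Omega)$. Proposition 2.4 $2^\circ$ with $k=t+a$ gives (5). The $C^m$-statement follows from Proposition 2.4 $1^\circ$, with $t_0=\kappa+1-a$.

In the situation of Theorem 1 the kernel is trivial by Lemma 1.1, so all these mappings are bijective. $\square$

**Remark 4.3.** The proofs apply without change to square matrices of symbols whose Hermitian part is positive definite.

On an ellipsoid, continuity is not needed in Theorem 1. An affine change of variables reduces to the ball, where Proposition 2.2 covers every measurable symbol with $\operatorname{Re}p\ge c|\xi|^{2a}$, $c>0$. We do not know whether continuity can be dropped on all strictly convex domains.

## 5. Nonhomogeneous boundary value problems

We recall two facts from [G15], Sections 2 and 5. First, the spaces $\mathcal E_\mu(\overline\Omega)$ are defined for all $\mu$. They equal $e^+d^\mu C^\infty(\overline\Omega)$ for $\mu>-1$, and satisfy
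$$\mathcal E_{\mu-1}=\mathcal E_\mu+\sum_j\partial_j\mathcal E_\mu .$$
Second, for each positive integer $M$ there is a surjective trace map
$$\varrho_{\mu,M}\colon\mathcal E_\mu(\overline\Omega)\to C^\infty(\partial\Omega)^M$$
with kernel $\mathcal E_{\mu+M}(\overline\Omega)$. For $M=1$ and $\mu>-1$ it is $u\mapsto\Gamma(\mu+1)(d^{-\mu}u)|_{\partial\Omega}$.

**Theorem 5.1.** *Let $\Omega$ and $P$ be as in Theorem 2, and let $M$ be a positive integer. Then*
$$\{r^+P,\varrho_{a-M,M}\}\colon\mathcal E_{a-M}(\overline\Omega)\to C^\infty(\overline\Omega)\times C^\infty(\partial\Omega)^M$$
*is Fredholm of index $0$. It is bijective when $P$ is as in Theorem 1.*

*Proof.* By (1.1),
$$r^+P\partial_ju=\partial_jr^+Pu-r^+P_ju,$$
where $P_j$ has the amplitude $(\partial_{x_j}+\partial_{y_j})p\in\mathcal A^{2a}$. Theorem 4.2 and induction on $M$ now show that every operator with amplitude in $\mathcal A^{2a}$ maps $\mathcal E_{a-M}(\overline\Omega)$ into $C^\infty(\overline\Omega)$.

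The trace map is surjective with kernel $\mathcal E_a(\overline\Omega)$. Hence the displayed operator has the same kernel as $r^+P\colon\mathcal E_a(\overline\Omega)\to C^\infty(\overline\Omega)$, and an isomorphic cokernel. $\square$

Theorem 3 is the case $M=1$.

## 6. Applications to stable operators

In this section $0<a<1$. The symbol of a stable operator (3) is continuous, even, homogeneous of degree $2a$ and positive, so Theorem 1 applies.

**Corollary 6.1.** *Let $\Omega$ be strictly convex and let $L$ be a stable operator with symbol $p$.*

$1^\circ$ *If $g$ is smooth with all derivatives bounded, the solution $u\in g+\dot H^a(\overline\Omega)$ of $r^+Lu=0$ lies in $g+\mathcal E_a(\overline\Omega)$.*

$2^\circ$ *The equilibrium distribution of $\overline\Omega$ lies in $e^+d^{-a}C^\infty(\overline\Omega)$. Here we mean the element $\mu\in\dot H^{-a}(\overline\Omega)$ of total mass $1$ that minimizes $\int|\hat\mu|^2p^{-1}d\xi$.*

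*Proof.* For $1^\circ$, note that $Lg$ is smooth, and apply Theorem 1 to $u-g$. In $2^\circ$, the Euler–Lagrange equation says that $r^+p^{-1}(D)\mu$ is constant. Apply Theorem 1 to the symbol $1/p$, with $-a$ in place of $a$. $\square$

The next example shows why the spaces of [G15] had to be replaced.

**Example 6.2.** On the ball let $u_N=\rho_+^a\cos Nx_1$, so that $\|u_N/\rho^a\|_{C^m}=O(N^m)$. Let $\theta$ be the first coordinate direction. A change of variables in (3) gives
$$D_\theta u_N(0,x')=F\big(N^2(1-|x'|^2)\big),$$
where
$$F(z)=2\int_0^\infty\frac{1-(1-\tau^2)_+^a\cos(\sqrt z\,\tau)}{\tau^{1+2a}}\,d\tau .$$
The function $F$ is entire, and $F^{(m)}(0)\ne0$ for all $m\ge1$. Hence $\|r^+D_\theta u_N\|_{C^m(\overline B)}\ge c_mN^{2m}$ for large $N$.

So, although $r^+D_\theta$ maps $\mathcal E_a(\overline B)$ into $C^\infty(\overline B)$, it loses half of the derivatives in the usual scales. In the scales $X^k$, $Y^k$ it loses none.

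*Proof of Theorem 4.* Theorem 1 shows that (1) implies (2), and (2) obviously implies (3).

Assume (3). For $\theta\in S$, let $u\in\mathcal E_a(\overline\Omega)$ solve $r^+Lu=1$ with $L=(-\Delta)^a+D_\theta$. Since $(-\Delta)^a$ is of type $a$, the function $r^+(-\Delta)^au$ is in $C^\infty(\overline\Omega)$ by [G15], Theorem 2.6. Therefore
$$g:=r^+D_\theta u\in C^\infty(\overline\Omega). \tag{6.1}$$

Let $B'\subset\Omega$ be a ball with center $z$ and radius $r$. By Proposition 2.2 with $j=0$ and scaling, $L(r^2-|x-z|^2)_+^a$ is a positive constant in $B'$. The weak maximum principle gives $u\ge0$, and then $u\ge c\,(r^2-|x-z|^2)_+^a$ with $c>0$. Using interior tangent balls, we conclude that $u/d^a>0$ on $\partial\Omega$.

Near $\partial\Omega$ we may thus write $u=d_+^av$. Here $d$ is the signed distance, $v\in C_0^\infty(\mathbb R^n)$ is nonnegative, and $v>0$ on $\partial\Omega$.

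Let $\theta$ be tangent to $\partial\Omega$ at $x_0$, and let $N$ be the interior unit normal there. Put
$$x_\delta=x_0+\delta N,\qquad b=\tfrac12\partial_\theta^2d(x_0).$$
We must show that $b<0$ for all such pairs $(x_0,\theta)$, and that $\Omega$ is convex.

The substitution $t=\sqrt\delta\,\tau$ in (3) gives
$$g(x_\delta)=\int_0^\infty F_\delta(\tau)\,\tau^{-1-2a}d\tau,$$
where
$$F_\delta(\tau)=\delta^{-a}\big(2u(x_\delta)-u(x_\delta+\sqrt\delta\tau\theta)-u(x_\delta-\sqrt\delta\tau\theta)\big).$$
Since $d(x_\delta)=\delta$ and $\nabla d(x_\delta)=N\perp\theta$, the functions $\delta^{-1}d(x_\delta+\sqrt\delta\tau\theta)$ converge to $1+b\tau^2$ in $C^2$ on bounded $\tau$-intervals as $\delta\to0$. Consequently
$$F_\delta(\tau)\to2v(x_0)\big(1-(1+b\tau^2)_+^a\big).$$
Moreover $|F_\delta(\tau)|\le C\tau^2$ for small $\tau$, and $F_\delta\le C$ everywhere because $u\ge0$.

*Negative curvature is impossible.* If $b>0$, the limit function has integral $-\infty$ against $\tau^{-1-2a}d\tau$. By Fatou's lemma $g(x_\delta)\to-\infty$, contradicting (6.1). Hence the second fundamental form is everywhere nonnegative. Since $\Omega$ is connected, it is convex, cf. [H94], Section 2.1.

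*Zero curvature is impossible.* Suppose that $b=0$. The set $I=\overline\Omega\cap(x_0+\mathbb R\theta)$ is a point or a segment contained in $\partial\Omega$. At each of its points, $\theta$ is tangent, the normal is $N$, and $b=0$. We may therefore choose $x_0$ so that $v(x_0)=\max_Iv$.

By convexity, $d\le\delta$ on $\Omega\cap(x_\delta+\mathbb R\theta)$. Thus $|F_\delta|\le C$, and dominated convergence gives $g(x_\delta)\to0$. By (6.1),
$$g(x_\delta)=O(\delta). \tag{6.2}$$

On the other hand, the same inequality $d\le\delta$ gives
$$\delta^{-a}g(x_\delta)\ge\int_0^\infty\big(2v(x_\delta)-(1_\Omega v)(x_\delta+t\theta)-(1_\Omega v)(x_\delta-t\theta)\big)\,t^{-1-2a}dt .$$
Since $v$ is smooth and nonnegative, the expression in parentheses is at least $-C\min(t^2,1)$. Its lower limit as $\delta\to0$ is at least
$$2v(x_0)-(1_Iv)(x_0+t\theta)-(1_Iv)(x_0-t\theta).$$
This is nonnegative for all $t$, and equals $2v(x_0)>0$ for large $t$. Fatou's lemma gives $\liminf\delta^{-a}g(x_\delta)>0$. As $a<1$, this contradicts (6.2).

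Hence $b<0$ for every boundary point and every tangent direction, and $\Omega$ is strictly convex. $\square$

## References

[AR20] N. Abatangelo and X. Ros-Oton, *Obstacle problems for integro-differential operators: higher regularity of free boundaries*, Adv. Math. **360** (2020), 106931.

[AG23] H. Abels and G. Grubb, *Fractional-order operators on nonsmooth domains*, J. London Math. Soc. **107** (2023), 1297–1350.

[AB75] R. J. Asaro and D. M. Barnett, *The non-uniform transformation strain problem for an anisotropic ellipsoidal inclusion*, J. Mech. Phys. Solids **23** (1975), 77–83.

[DKK17] B. Dyda, A. Kuznetsov and M. Kwaśnicki, *Fractional Laplace operator and Meijer G-function*, Constr. Approx. **45** (2017), 427–448.

[E81] G. Eskin, *Boundary value problems for elliptic pseudodifferential equations*, Amer. Math. Soc., Providence, 1981.

[G15] G. Grubb, *Fractional Laplacians on domains, a development of Hörmander's theory of $\mu$-transmission pseudodifferential operators*, Adv. Math. **268** (2015), 478–528.

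[GR26] F. Grube and X. Ros-Oton, *Boundary regularity for general elliptic operators of order $2s$*, arXiv:2605.18711.

[H71] L. Hörmander, *Fourier integral operators I*, Acta Math. **127** (1971), 79–183.

[H94] L. Hörmander, *Notions of convexity*, Birkhäuser, Boston, 1994.

[LS75] B. F. Logan and L. A. Shepp, *Optimal reconstruction of a function from its projections*, Duke Math. J. **42** (1975), 645–659.

[M20] F. Monard, *Functional relations, sharp mapping properties, and regularization of the X-ray transform on disks of constant curvature*, SIAM J. Math. Anal. **52** (2020), 5675–5702.

[P98] P. Petrushev, *Approximation by ridge functions and neural networks*, SIAM J. Math. Anal. **30** (1998), 155–189.

[R16] X. Ros-Oton, *Nonlocal elliptic equations in bounded domains: a survey*, Publ. Mat. **60** (2016), 3–26.

[RS16] X. Ros-Oton and J. Serra, *Regularity theory for general stable operators*, J. Differential Equations **260** (2016), 8675–8715.

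[RV16] X. Ros-Oton and E. Valdinoci, *The Dirichlet problem for nonlocal operators with singular kernels: convex and nonconvex domains*, Adv. Math. **288** (2016), 732–790.

[W44] G. N. Watson, *A treatise on the theory of Bessel functions*, 2nd ed., Cambridge University Press, 1944.
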